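\documentclass{amsart}
\usepackage{amsmath,amssymb,combelow,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\def\fg{{\mathfrak{g}}}
\def\fa{{\mathfrak{a}}}
\def\fb{{\mathfrak{b}}}
\def\fm{{\mathfrak{m}}}
\def\fS{{\mathfrak{S}}}
\def\BC{{\mathbb{C}}}
\def\BZ{{\mathbb{Z}}}
\def\CC{{\mathcal{C}}}
\def\CF{{\mathcal{F}}}
\def\CG{{\mathcal{G}}}
\def\CJ{{\mathcal{J}}}
\def\CN{{\mathcal{N}}}
\def\CO{{\mathcal{O}}}
\def\CQ{{\mathcal{Q}}}
\def\CY{{\mathcal{Y}}}
\def\UU{\mathbf{U}}
\def\br{\mathbf{r}}
\def\bT{\mathbf{T}}
\def\sM{\mathsf{M}}
\def\sK{\mathsf{K}}
\def\ph{\varphi}
\def\be{\bar{e}}
\def\bff{\bar{f}}
\def\bph{\bar{\varphi}}
\DeclareMathOperator*{\Res}{Res}

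\begin{document}

\title{Folding is a monoidal equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the folding of $q$-characters to a functor, and prove that it is an equivalence of monoidal categories $\CC_{\BZ}\simeq\CC^\sigma_{\BZ}$ between finite-dimensional modules of untwisted and twisted quantum affine algebras. For every symmetrizable Kac--Moody Lie algebra with an automorphism, the functor is defined on shifted category $\CO$, where it is an equivalence block by block. This categorifies a theorem of Negu\cb{t} and Wang.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $\fg$ be a simple Lie algebra of type ADE, and let $\sigma$ be an automorphism of its Dynkin diagram. The quantum affine algebra $U_q(L\fg)$ and its twisted version $U_q(L\fg^\sigma)$ are Hopf algebras of different ranks, and yet their finite-dimensional modules look alike. Hernandez \cite{H1} expressed this by a ring isomorphism
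\begin{equation}\label{eqn:k0}
K_0(\CC_{\BZ})\xrightarrow{\sim}K_0(\CC^\sigma_{\BZ})
\end{equation}
which folds $q$-characters and matches Kirillov--Reshetikhin modules. It was conjectured to match all simple modules. Fujita and Qin \cite{FQ} proved this for involutions in types $A$ and $D$. Negu\cb{t} and Wang \cite{NW} proved it in general, and extended the equality of $q$-characters to simple modules of shifted quantum loop algebras.

\medskip

\noindent Characters do not determine extensions, morphisms or the submodules of a tensor product. Accordingly, \cite{NW} asks for a functor between the categories $\CO$ which induces \eqref{eqn:k0}. The closest results known to us come from quantum affine Schur--Weyl duality. In type $A$, the two categories receive functors from a common source \cite{KKKO}. In all types, Naoi \cite[Corollary 6.1.4]{Na} proved that the subcategories $\CC_Q$, each generated by finitely many fundamental modules, are monoidally equivalent. Cluster structures on the two sides are compared in \cite{CFM}.

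\medskip

\noindent In this paper, we construct the functor and show that:

\begin{itemize}[leftmargin=*]
\item it is a monoidal equivalence on the whole of $\CC_{\BZ}$, in every type;
\item it is an equivalence on every block of shifted category $\CO$, for every symmetrizable Kac--Moody Lie algebra.
\end{itemize}

\subsection{Finite-dimensional modules}

Throughout, $q\in\BC^*$ is not a root of unity, $m$ is the order of $\sigma$, and $\omega$ is a primitive $m$-th root of unity. Fix $P\subset\BC^*$ such that
\begin{equation}\label{eqn:P}
qP=P,\qquad P\cap\omega^kP=\varnothing\quad\text{for }0<k<m.
\end{equation}
Let $I$ be the set of vertices of the Dynkin diagram. A loop weight $\psi=(\psi_i(z))_{i\in I}$ folds to the twisted loop weight $\rho(\psi)$ with components $\prod_{k=1}^m\psi_{\sigma^k(i)}(\omega^kz)$. We write $V_\psi$ for the loop weight spaces of a module $V$, and $L(\psi)$ for the simple module of highest loop weight $\psi$. The loop weight $Y_{i,s}$ has $i$-th component $\frac{zq-sq^{-1}}{z-s}$ and all other components $1$.

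Let $\CC_P$ (respectively $\CC_P^\sigma$) be the category of finite-dimensional $U_q(L\fg)$-modules (respectively $U_q(L\fg^\sigma)$-modules) whose composition factors are of the form $L(\psi)$ (respectively $L(\rho(\psi))$), with $\psi$ a product of various $Y_{i,s}$, $s\in P$. For $P=q^{\BZ}$, these are $\CC_{\BZ}$ and $\CC^\sigma_{\BZ}$. If $P$ is maximal subject to \eqref{eqn:P}, then $\CC_P^\sigma$ consists of all finite-dimensional $U_q(L\fg^\sigma)$-modules of type $1$, by the classification in \cite{CP2}.

\begin{theorem}\label{thm:finite}
There is an equivalence of abelian monoidal categories
\[
\CF:\CC_P\xrightarrow{\sim}\CC_P^\sigma
\]
with respect to the Drinfeld--Jimbo coproducts. It is the identity on underlying vector spaces, and satisfies $\CF(V)_{\rho(\psi)}=V_\psi$ and $\CF(L(\psi))\cong L(\rho(\psi))$.
\end{theorem}

\subsection{Category \texorpdfstring{$\CO$}{O}}

Now let $\fg$ be any symmetrizable Kac--Moody Lie algebra with a diagram automorphism $\sigma$. Consider the category $\CO$ of all shifted quantum loop algebras of $\fg$ (Definition~\ref{def:O}). Let $\CO_P$ consist of the modules whose loop weights have all their zeros and poles in $\BC^*$ contained in $P$, and let $\CO_P^\sigma$ be its twisted analogue. These categories split into \emph{blocks} $\CO_{[\psi]}$, $\CO^\sigma_{[\bar\psi]}$, according to the class of the loop weights modulo the loop roots.

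\begin{theorem}\label{thm:abelian intro}
There is an exact functor $\CF:\CO_P\to\CO_P^\sigma$, equal to the identity on underlying vector spaces, which restricts to an isomorphism of categories
\[
\CO_{[\psi]}\xrightarrow{\sim}\CO^\sigma_{[\rho(\psi)]}
\]
on every block. All blocks of $\CO_P^\sigma$ arise in this way. Moreover, $V_\psi\subseteq\CF(V)_{\rho(\psi)}$ and $\CF(L(\psi))\cong L(\rho(\psi))$.
\end{theorem}

\noindent Taking $q$-characters gives the identity $\rho(\chi_q(L(\psi)))=\chi_q(L(\rho(\psi)))$ of \cite[Theorem 1.4]{NW}; see Remark~\ref{rem:zeros} about its hypothesis. One has to work block by block because $\rho$ kills some constant loop weights. Theorem~\ref{thm:abelian} is a version for foldings and coverings of more general quivers.

\begin{theorem}\label{thm:monoidal intro}
If $\fg$ is of type ADE, then the restriction of $\CF$ to the $U_q(L\fg)$-modules in $\CO_P$, finite-dimensional or not, is a monoidal functor.
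\end{theorem}

\subsection{Methods}

The functor multiplies the currents $e(z)$ and $f(z)$ by functions of the Cartan currents. This idea is due to Gautam and Toledano Laredo, who used it to pass from Yangians to quantum loop algebras \cite{GTL1}, and who found a meromorphic tensor structure for the deformed Drinfeld coproducts \cite{GTL2}. The observation that makes it work here is the one behind \cite{NW}: folded and unfolded zeta functions differ by a factor which is invertible near $P$.

Unipotent twists relating the Drinfeld and Drinfeld--Jimbo coproducts appear in \cite{KT,GTLW}. They have poles at the spectral parameters which matter to us. We avoid them by means of a uniqueness theorem (Theorem~\ref{thm:rigid}), which says that a tensor product of triangular shape is determined by its leading terms. Its inductive proof is in the spirit of Lusztig's construction of the quasi-$R$-matrix \cite[Section 4.1]{Lu}.

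\subsection{Applications and further directions}

By Theorem~\ref{thm:finite}, folding preserves Hom and Ext groups in $\CC_P$, duals, and the lattice of submodules of every tensor product. Thus any statement about heads, socles or cyclicity of tensor products in types ADE holds in the twisted types as well.

We do not construct tensor products for shifted or toroidal algebras. In simply-laced Kac--Moody types, Theorem~\ref{thm:monoidal} shows that $\CF$ respects any tensor products of triangular shape. We have not checked whether those of \cite{N} have this shape.

\subsection{Plan of the paper}

\begin{itemize}[leftmargin=*]
\item Section~\ref{sec:algebras} describes modules in category $\CO$ by local data.
\item Section~\ref{sec:functor} constructs $\CF$ and proves Theorem~\ref{thm:abelian intro}.
\item Section~\ref{sec:tensor} proves Theorems~\ref{thm:monoidal intro} and \ref{thm:finite}.
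\item The Appendices prove the auxiliary Propositions~\ref{prop:density} and \ref{prop:dj}.
\end{itemize}

\section{Quantum loop algebras}\label{sec:algebras}

We set up a notation which treats twisted and untwisted algebras together.

\begin{itemize}[leftmargin=*]
\item Subsections~\ref{sub:algebras}--\ref{sub:O} define the algebras and their category $\CO$.
\item Subsections~\ref{sub:local}--\ref{sub:rules} localize the relations in the spectral parameter.
\item Subsection~\ref{sub:highest} constructs highest weight modules.
\end{itemize}

\subsection{Exchange functions and algebras}\label{sub:algebras}

Let $I$ be a finite set and consider the curve $\Sigma=I\times\BC^*$. A function on $\Sigma$ is an $I$-tuple of functions of $z$, and is called constant if all its entries are. An \emph{exchange function} is a rational function $g$ on $\Sigma\times\Sigma$ with $g(x,y)g(y,x)=1$, whose components have the form
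\[
g_{ij}(z,w)=G_{ij}\big(z^{k_{ij}}/w^{l_{ij}}\big),\qquad k_{ij},l_{ij}\geq1,
\]
for rational functions $G_{ij}$ which are finite and non-zero at $0$ and $\infty$. The \emph{loop roots} are the functions $A_y=g(\cdot,y)$, for $y\in\Sigma$. We assume that none of them is constant.

For $p\in\BC[\Sigma^n]$, define
\[
\Upsilon(p)=\sum_{\tau\in\fS_n}p(y_{\tau(1)},\dots,y_{\tau(n)})\prod_{k<l,\ \tau(k)>\tau(l)}g(y_{\tau(k)},y_{\tau(l)}).
\]
This map is linear over $\Lambda_n=\BC[\Sigma^n]^{\fS_n}$. Let $D\in\Lambda_n$ be the product over $k\neq l$ of the denominators of $g(y_k,y_l)$, so that $D\Upsilon$ takes values in $\BC[\Sigma^n]$. Since $\Upsilon(p\otimes p')$ is obtained from $\Upsilon(p)$ and $\Upsilon(p')$ by a sum over shuffles, $\operatorname{Ker}\Upsilon$ is a two-sided ideal of the tensor algebra of $\BC[\Sigma]$.

\begin{definition}\label{def:algebra}
For $\br\in\BZ^I$, the algebra $\UU^{\br}$ is generated by the coefficients of
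\[
e_i(z)=\sum_{d\in\BZ}e_{i,d}z^{-d},\qquad f_i(z)=\sum_{d\in\BZ}f_{i,d}z^{-d},\qquad\ph_i^\pm(z)=\sum_{d\geq0}\ph^\pm_{i,d}z^{\mp d}.
\]
The $\ph^\pm_{i,d}$ commute, the $\ph^\pm_{i,0}$ are invertible, and
\begin{gather}
\ph^\pm_i(z)e_j(w)=g_{ij}(z,w)e_j(w)\ph_i^\pm(z),\quad f_j(w)\ph^\pm_i(z)=g_{ij}(z,w)\ph_i^\pm(z)f_j(w),\label{eqn:r1}\\
[e_i(z),f_j(w)]=\delta_{ij}\delta(z/w)\big(\ph_i^+(z)-z^{-r_i}\ph_i^-(z)\big),\label{eqn:r2}\\
e^{(n)}(p)=f^{(n)}(p)=0\quad\text{whenever }\Upsilon(p)=0.\label{eqn:r3}
\end{gather}
In \eqref{eqn:r1} we expand in $z^{\mp1}$. The linear maps $e,f:\BC[\Sigma]\to\UU^{\br}$ send $z^d$ on the $i$-th component to $e_{i,d},f_{i,d}$, and
\[
e^{(n)}(p_1\otimes\dots\otimes p_n)=e(p_1)\cdots e(p_n),\qquad f^{(n)}(p_1\otimes\dots\otimes p_n)=f(p_n)\cdots f(p_1).
\]
\end{definition}

\noindent If $g_{ij}(z,w)=\zeta_{ij}(z/w)/\zeta_{ji}(w/z)$, then $\Upsilon(p)\prod_{k<l}\zeta(y_k,y_l)$ is the image of $e^{(n)}(p)$ in the shuffle algebra. Hence $\UU^{\br}$ is the algebra of \cite[Definition 4.1]{NW}, up to rescaling each $f_i(z)$. Such rescalings affect nothing below.

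\subsection{Category \texorpdfstring{$\CO$}{O}}\label{sub:O}

We grade $\UU^{\br}$ by $\deg e=1$, $\deg f=-1$, $\deg\ph^\pm=0$.

\begin{definition}\label{def:O}
An object of $\CO$ is a direct sum $V$ of $\frac12\BZ$-graded modules over various $\UU^{\br}$, such that the graded pieces $V_d$ are finite-dimensional and vanish for $d\gg0$, and the $\ph^+_{i,0}$ act semisimply. Morphisms preserve the grading and $\br$.

If $g(0,w)g(\infty,w)=1$, the elements $\ph^+_{i,0}\ph^-_{i,0}$ are central. In this case, $\CO^\circ\subset\CO$ denotes the full subcategory where $\br=0$ and these elements act by $1$.
\end{definition}

\noindent In finite type, the modules in the category $\CO$ of \cite{H2} carry such a grading, given by the heights of their weights relative to a base point. Half-integers are allowed because they occur as heights of integral weights.

\begin{lemma}\label{lem:rational}
On each $V_d$, the maps $e$ and $f$ kill an ideal of finite codimension in $\BC[\Sigma]$. Moreover, $\ph_i^+(z)$ and $z^{-r_i}\ph_i^-(z)$ are the expansions of one rational function $\ph_i(z)$.
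\end{lemma}

\begin{proof}
Fix $i$, and choose $j$ with $g_{ji}$ non-constant. By \eqref{eqn:r1}, some coefficient $H$ of $\log(\ph_j^+(z)/\ph^+_{j,0})$ satisfies $[H,e(p)]=e(\pi p)$ and $[H,f(p)]=-f(\pi p)$ for all $p$ on the $i$-th component, where $\pi$ is a non-constant monomial. The first statement follows from the Cayley--Hamilton theorem for $\operatorname{ad}H$ on $\operatorname{Hom}(V_d,V_{d\pm1})$. By \eqref{eqn:r2}, a non-zero Laurent polynomial then kills $\ph_i^+(z)-z^{-r_i}\ph_i^-(z)$ on $V_d$, which gives the second.
\end{proof}

\noindent Let $\CG$ be the group of \emph{loop weights}, i.e. of rational functions on $\Sigma$ whose entries are finite and non-zero at $\infty$. Let $\CN$ be the space of rational functions whose entries vanish at $\infty$ and are regular at $0$. A \emph{test ring} is a finite-dimensional commutative local $\BC$-algebra $(B,\fm_B)$, and we put
\[
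\CG(B)=\{\psi\exp(\nu)\ |\ \psi\in\CG,\ \nu\in\fm_B\otimes\CN\}.
\]
Every $V_d$ is the sum of the generalized eigenspaces $V_{d,\psi}$ of $\ph=(\ph_i(z))_{i\in I}$, and we set $V_\psi=\bigoplus_dV_{d,\psi}$. On $V_{d,\psi}$, the $\ph^\pm_{i,k}$ generate a test ring $B$, and $\ph$ acts by an element of $\CG(B)$. Indeed, $\ph^+_{i,0}$ is a scalar there and $\ph^-_{i,0}$ is invertible.

\subsection{Local relations}\label{sub:local}

Call $X\subseteq\Sigma$ \emph{closed} if $g$ is regular and non-zero at $(x,y)$ whenever exactly one of $x,y$ lies in $X$. Define $\CG_X\subseteq\CG$ by requiring all zeros and poles in $\Sigma$ to lie in $X$, and $\CN_X\subseteq\CN$ by requiring all poles to lie in $X$. This yields $\CG_X(B)\subseteq\CG(B)$. Let $\CQ\subseteq\CG_X$ be generated by the $A_y$ with $y\in X$. Let $\CO_X$ and $\CO^\circ_X$ be the subcategories of modules whose loop weights lie in $\CG_X$.

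A \emph{distribution at $y\in\Sigma$} is a linear map $e_y:\BC[[w-y]]\to\operatorname{End}(V)$ which kills a power of $(w-y)$ on each $V_d$. We write $e(w)$ for a family $(e_y)$, almost all of whose members vanish on any given $V_d$. If $R(w)=\sum_kR_k(w-y)^k$ has operator coefficients, then $e(w)R(w)$ denotes the distribution $p\mapsto\sum_ke_y(p\cdot(w-y)^k)R_k$, and similarly for $R(w)e(w)$. Given an $\fS_n$-orbit $\mathbf o\subset X^n$, a \emph{germ at $\mathbf o$} is a tuple of formal power series, one at each point of $\mathbf o$. The formula for $\Upsilon$ applies to germs. So do $e^{(n)}$ and $f^{(n)}$, by summing over the points of $\mathbf o$.

\begin{proposition}\label{prop:local}
Let $X$ be closed. An object of $\CO_X$ is the same as:
\begin{itemize}[leftmargin=*]
\item a graded vector space $V=\bigoplus V_{d,\psi}$, with $V_d$ finite-dimensional and zero for $d\gg0$;
\item on each $V_{d,\psi}$, an operator-valued rational function $\ph$ with reduction $\psi$, which lies in $\CG_X(B)$ for a test ring $B\subseteq\operatorname{End}(V_{d,\psi})$;
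\item families $e(w),f(w)$ of distributions at the points of $X$, of degrees $1$ and $-1$;
\end{itemize}
subject to the relations
\begin{gather}
\ph\, e(w)=e(w)A_w\ph,\qquad\ph f(w)=f(w)A_w^{-1}\ph,\label{eqn:l1}\\
[e_x(p),f_y(p')]=\delta_{xy}\Res_{x}\Big(pp'\ph\,\frac{dz}z\Big),\label{eqn:l2}\\
e^{(n)}(p)=f^{(n)}(p)=0\quad\text{for all germs $p$ with }\Upsilon(p)=0.\label{eqn:l3}
\end{gather}
The operators $e_y(p)$ and $f_y(p)$ map $V_\psi$ to $V_{\psi A_y}$ and $V_{\psi A_y^{-1}}$, respectively.
\end{proposition}

\begin{proof}
First take $X=\Sigma$. By Lemma~\ref{lem:rational} and the Chinese remainder theorem, $e=\sum e_y$ and $f=\sum f_y$. Relations \eqref{eqn:r1} are the expansions of \eqref{eqn:l1} at $\infty$ and $0$, and \eqref{eqn:l1} implies the last statement. Relation \eqref{eqn:r2} is equivalent to \eqref{eqn:l2} by the residue theorem; the shift $\br$ is the order of the pole of $\psi$ at $0$.

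On $V_d$, the maps $e^{(n)},f^{(n)}$ kill $\fb\BC[\Sigma^n]$ for an ideal $\fb\subset\Lambda_n$ of finite codimension. The ring of germs at $\mathbf o$ is the completion of the finite $\Lambda_n$-module $\BC[\Sigma^n]$ at $\mathbf o$. Completion is exact, so the kernel of $D\Upsilon$ on germs is the completion of its kernel on $\BC[\Sigma^n]$. Hence the global kernel and the sum of the local kernels have the same image in $\BC[\Sigma^n]/\fb\BC[\Sigma^n]$. This shows that \eqref{eqn:r3} is equivalent to \eqref{eqn:l3}.

Now let $V\in\CO_X$ and $y\notin X$. The function $A_y$ has a zero or a pole, and it has none in $X$. Thus $\psi A_y^{\pm1}\notin\CG_X$ for $\psi\in\CG_X$, and so $e_y=f_y=0$. By \eqref{eqn:l2}, $\ph$ is regular at $y$, whence $\ph\in\CG_X(B)$.
\end{proof}

\noindent In particular, every object of $\CO_X$ is a direct sum of objects of the \emph{blocks} $\CO_{[\psi]}$, which consist of the modules with all loop weights in $\psi\CQ$.

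\subsection{Functions of the Cartan currents}\label{sub:rules}

A \emph{rule} $\chi$ assigns an element $\chi(\phi)\in B$ to every $\phi\in\CG_X(B)$, compatibly with homomorphisms of test rings. It defines an operator $\chi(\ph)$ on every object of $\CO_X$.

A linear map which intertwines the actions of $\phi\in\CG_X(B)$ and $\phi'\in\CG_X(B')$ also intertwines $\chi(\phi)$ and $\chi(\phi')$. Indeed, if the map is non-zero then $\phi,\phi'$ have the same reduction, and one applies $\chi$ to the pair $(\phi,\phi')$ over the local subring of $B\times B'$ generated by its coefficients. Therefore $\chi(\ph)$ commutes with morphisms, preserves $\ph$-stable subspaces, and acts on their quotients by the same rule. Viewing $A_w\ph$ as a loop weight over $B[w]/(w-y)^N$, we also deduce from \eqref{eqn:l1} that
\begin{equation}\label{eqn:rule}
\chi(\ph)e(w)=e(w)\chi(A_w\ph),\qquad\chi(\ph)f(w)=f(w)\chi(A_w^{-1}\ph).
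\end{equation}

\subsection{Highest weight modules}\label{sub:highest}

We need the modules of \cite{HN} and \cite[Section 4.1]{NW} over test rings. Call $V\in\CO$ \emph{minimal} if it is generated by its top graded piece, and no non-zero vector of lower degree is killed by all $e(p)$. The second condition says that every non-zero submodule meets the top piece.

\begin{proposition}\label{prop:highest}
For $\phi\in\CG_X(B)$ with reduction $\psi$, there is a minimal module $L(\phi)\in\CO_{[\psi]}$ with top piece $B$, in any prescribed degree, on which $\ph$ acts by $\phi$.
\end{proposition}

\begin{proof}
Let the top degree be $0$. Let $M$ be the free $B$-algebra on the $f_{i,d}$, and let $v=1\in M$. Declare that $e(p)v=0$ and that $\ph^\pm$ act on $v$ through the expansions of $\phi$. Relations \eqref{eqn:r1}--\eqref{eqn:r2} then define $B$-linear operators $\ph^\pm$ and $e(p)$ on $M$, by commuting them past the $f$'s. These operators satisfy \eqref{eqn:r1}--\eqref{eqn:r2}; the relation between $\ph^\pm$ and $e$ holds because of the delta function in \eqref{eqn:r2}. We have
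\begin{equation}\label{eqn:residue}
\begin{split}
e^{(n)}(p)&f(p_n)\cdots f(p_1)v=e(p_1)\cdots e(p_n)f^{(n)}(p)v\\
&=\Res_{y_n}\cdots\Res_{y_1}\Big[\Upsilon(p)\prod_{k<l}g(y_k,y_l)\prod_{k=1}^np_k(y_k)\phi(y_k)\frac{dy_k}{y_k}\Big]v,
\end{split}
\end{equation}
where $\Res_{y_k}$ sums over the poles in $\Sigma$ which do not depend on the later variables. To see this, move the $e$'s to the right. Each term matches the $k$-th factor $e$ with the factor $f(p_{\tau(k)})$, for some $\tau\in\fS_n$. Moving the resulting Cartan currents to $v$ produces the product of $g(y_{\tau(k)},y_{\tau(l)})$ over all $k<l$ with $\tau(k)<\tau(l)$, which gives the $\tau$-th term on the right. The middle expression equals the first by the anti-automorphism $e\leftrightarrow f$.

Let $L=L(\phi)$ be the quotient of $M$ by its largest graded submodule that misses $Bv$. Since $\operatorname{Ker}\Upsilon$ is a two-sided ideal, \eqref{eqn:residue} shows that \eqref{eqn:r3} holds on $L$.

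We show by induction that $L_{-n}$ is finite-dimensional, and that $\ph$ acts on it by a rational function with poles in $X$ and eigenvalues in $\psi\CQ$. Suppose that an ideal $\fa\subset\BC[\Sigma]$ of finite codimension, supported in $X$, satisfies $f(\fa)L_{1-n}=0$. Shrink it so that it also clears the poles of $\ph$ on $L_{-n}$. By \eqref{eqn:r2}, $f(\fa)L_{-n}$ is killed by all $e(p)$, and hence is zero. Thus $L_{-n-1}$ is a quotient of $(\BC[\Sigma]/\fa)\otimes L_{-n}$, on which $\ph$ acts as $A_w^{-1}\otimes\ph$. This completes the induction.
\end{proof}

\noindent For $B=\BC$, one obtains the simple module $L(\psi)$.

\section{The folding functor}\label{sec:functor}

We now compare the categories $\CO$ of two exchange functions.

\begin{itemize}[leftmargin=*]
\item Subsections~\ref{sub:setting}--\ref{sub:km} state our hypotheses and check them in Kac--Moody types.
\item Subsections~\ref{sub:gauge}--\ref{sub:theorem} construct the functor and its inverse.
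\end{itemize}

\subsection{Foldings and coverings}\label{sub:setting}

Let $g$ and $\bar g$ be exchange functions on $\Sigma$ and $\bar\Sigma$; objects attached to $\bar g$ carry a bar. Let $\rho:\Sigma\to\bar\Sigma$ be a surjection, given on the $i$-th component by $z\mapsto c_iz^{m_i}$ with $m_i\geq1$. For a loop weight $\phi$, put
\[
\rho(\phi)(\bar x)=\prod_{\rho(x)=\bar x}\phi(x),\qquad h(\phi)(x)=\frac{\rho(\phi)(\rho(x))}{\phi(x)},\qquad u(x,y)=\frac{\bar g(\rho(x),\rho(y))}{g(x,y)}.
\]
We fix a closed set $X\subseteq\Sigma$, and assume that:

\begin{enumerate}[label=(F\arabic*)]
\item $\rho(A_y)=\bar A_{\rho(y)}$ for all $y\in\Sigma$;
\item $\rho$ is injective on $X$;
\item $u(x,x)=1$ for all $x\in X$;
\item the only constant in $\CQ$ is $1$.
\end{enumerate}

\noindent By (F1), the set $\bar X=\rho(X)$ is closed, and $u(x,y)=h(A_y)(x)$. By (F2), the other points in the fiber of any $x\in X$ lie outside $X$. Hence $h(\phi)$ is regular and invertible on $X$ for every $\phi\in\CG_X(B)$, and so is $u$ on $X\times X$. We use $\rho$ to identify the formal neighborhoods of $x\in X$ and $\rho(x)\in\bar X$.

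The foldings and coverings of quivers in \cite[Sections 4.5--4.6]{NW} over $\BC$ satisfy (F1) and (F2) for $X=\bigsqcup_i\{i\}\times P_i$. This set is closed if the inclusions $P_j\subseteq P_iq_\alpha$ assumed there are equalities. Then (F3) holds because $\bar\zeta/\zeta$ is invertible at $(x,x)$. These equalities, (F4), and the non-constancy of loop roots are additional hypotheses for general quivers. They are automatic in the following example.

\subsection{Main example: Kac--Moody Lie algebras}\label{sub:km}

Let $(d_{ij})$ be the symmetrized Cartan matrix of $\fg$, assumed $\sigma$-invariant, and set
\[
g_{ij}(z,w)=\frac{zq^{d_{ij}}-w}{z-wq^{d_{ij}}},\qquad X=I\times P.
\]
The group $\BZ/m\BZ$ acts freely on $\Sigma$ by $\sigma(i,z)=(\sigma(i),\omega z)$. Let $\rho:\Sigma\to\bar\Sigma$ be the quotient. The component of $\bar\Sigma$ below a chosen representative $i$ of an orbit has coordinate $z^{m_i}$, where $m_i$ is the order of the stabilizer of $i$. Put
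\[
\bar g(\rho(x),\rho(y))=\prod_{k=1}^mg(\sigma^kx,y).
\]
The algebras $\bar\UU^{\br}$ are the shifted twisted quantum loop algebras of \cite{NW}. The categories in Theorem~\ref{thm:abelian intro} are $\CO_P=\CO_X$ and $\CO^\sigma_P=\bar\CO_{\bar X}$.

Condition (F1) holds by definition. By \eqref{eqn:P}, the set $X$ is closed and (F2) holds. Loop roots are non-constant because $q$ is not a root of unity. For $x$ on the $i$-th component,
\[
u(x,x)=\prod_{k=1}^{m-1}\frac{\omega^kq^{d_k}-1}{\omega^k-q^{d_k}},\qquad d_k=d_{\sigma^k(i)i}=d_{m-k}.
\]
The factors $k$ and $m-k$ are mutually inverse, and the factor $k=m/2$ equals $1$. This gives (F3). Finally, every $\psi\in\CQ$ has $\psi_i(\infty)=\psi_i(0)^{-1}\in q^{\BZ}$, which gives (F4).

In finite type, we use the following known identifications. The quotients of $\UU^0$ and $\bar\UU^0$ by the relations $\ph^+_{i,0}\ph^-_{i,0}=1$ are the Drinfeld realizations of $U_q(L\fg)$ and $U_q(L\fg^\sigma)$ \cite[Section 2.7, Propositions 3.4 and 3.7]{NW}. These are in turn the Drinfeld--Jimbo algebras with trivial central charge \cite{B,D2}.

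\subsection{The gauge}\label{sub:gauge}

We return to the generality of Subsection~\ref{sub:setting}.

\begin{lemma}\label{lem:gauge}
For each $x\in X$ there are series $a_z(\phi),b_z(\phi)\in B[[z-x]]^\times$, multiplicative in $\phi\in\CG_X(B)$, whose coefficients are rules, and such that
\[
a_z(\phi)b_z(\phi)=h(\phi)(z).
\]
Moreover, the series $\gamma(z,w)=a_z(A_w)$ satisfies
\begin{equation}\label{eqn:gamma}
\frac{\gamma(z,w)}{\gamma(w,z)}=u(z,w),\qquad b_w(A_z)=\gamma(z,w)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We have $u(x,y)=h(A_y)(x)=u(y,x)^{-1}$. Hence $\Omega(A_x,A_y)=u(x,y)$ extends to a well-defined bicharacter of $\CQ$, which is alternating by (F3). By (F4), $\CQ$ embeds in the group of divisors on $X$, so it is free abelian. Choose an ordered basis $(\beta_\mu)$. Define a bicharacter $\kappa$ by $\kappa(\beta_\mu,\beta_{\mu'})=\Omega(\beta_\mu,\beta_{\mu'})$ if $\mu<\mu'$, and $1$ otherwise. Since $\BC^*$ is divisible, $\kappa(A_x,\cdot)$ extends to a character $\eta_x$ of $\CG_X$. By construction, $\eta_x(A_y)/\eta_y(A_x)=u(x,y)$. For $\phi$ with reduction $\psi$, put
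\[
a_z(\phi)=\eta_x(\psi)\left(\frac{h(\phi)(z)}{h(\psi)(x)}\right)^{1/2},\qquad b_z(\phi)=\frac{h(\phi)(z)}{a_z(\phi)},
\]
where the square root is the one congruent to $1$ modulo the maximal ideal of $B[[z-x]]$. Then $\gamma(z,w)=\eta_x(A_y)(u(z,w)/u(x,y))^{1/2}$ near $(x,y)$, and \eqref{eqn:gamma} follows.
\end{proof}

\subsection{The theorem}\label{sub:theorem}

For $V\in\CO_X$, write $a(z)=a_z(\ph)$ and $b(z)=b_z(\ph)$. Define
\begin{equation}\label{eqn:functor}
\bph=\rho(\ph),\qquad\be(z)=e(z)a(z),\qquad\bff(z)=m_i\,b(z)f(z),
\end{equation}
where $i$ labels the component on which $z$ lies.

\begin{theorem}\label{thm:abelian}
Assume \emph{(F1)--(F4)}. Formulas \eqref{eqn:functor} define an exact functor $\CF:\CO_X\to\bar\CO_{\bar X}$, equal to the identity on graded vector spaces. It restricts to isomorphisms $\CO_{[\psi]}\xrightarrow{\sim}\bar\CO_{[\rho(\psi)]}$ for all $\psi\in\CG_X$, and every block of $\bar\CO_{\bar X}$ arises in this way. It preserves minimal modules, and $\CF(L(\psi))\cong L(\rho(\psi))$.
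\end{theorem}

\begin{proof}
We verify the relations of Proposition~\ref{prop:local}. Relation \eqref{eqn:l1} follows from \eqref{eqn:rule} and (F1). By \eqref{eqn:rule} and \eqref{eqn:gamma},
\begin{align*}
a(z)e(w)&=\gamma(z,w)e(w)a(z),&a(z)f(w)&=\gamma(z,w)^{-1}f(w)a(z),\\
b(w)e(z)&=\gamma(z,w)^{-1}e(z)b(w),&b(w)f(z)&=\gamma(z,w)f(z)b(w).
\end{align*}
Hence $e(z)a(z)b(w)f(w)=b(w)e(z)f(w)a(z)$, and therefore
\[
[e(z)a(z),b(w)f(w)]=b(w)[e(z),f(w)]a(z).
\]
We have $ab\ph=\bph$ near $X$, and the form $d\bar z/\bar z$ pulls back to $m_i\,dz/z$. This proves \eqref{eqn:l2} for the barred operators. Next,
\begin{align*}
\be(z_1)\cdots\be(z_n)&=\Gamma\cdot e(z_1)\cdots e(z_n)\prod_ka(z_k),&\Gamma&=\prod_{k<l}\gamma(z_k,z_l),\\
\bff(z_n)\cdots\bff(z_1)&=\Gamma'\cdot\prod_km_{i_k}b(z_k)\cdot f(z_n)\cdots f(z_1),&\Gamma'&=\prod_{k<l}\gamma(z_l,z_k)^{-1}.
\end{align*}
Permuting the variables by $\tau$ multiplies both $\Gamma$ and $\Gamma'$ by the product of $u(z_{\tau(k)},z_{\tau(l)})$ over the inversions of $\tau$. Thus $\Upsilon(\Gamma p)=\Gamma\bar\Upsilon(p)$ and $\Upsilon(\Gamma'p)=\Gamma'\bar\Upsilon(p)$ for every germ $p$. On each $V_{d,\psi}$, the products $\prod_k a(z_k)$ and $\prod_k m_{i_k}b(z_k)$ are finite sums of operators multiplied by symmetric scalar germs. As $\Upsilon$ is linear over symmetric germs, \eqref{eqn:l3} for $e,f$ implies \eqref{eqn:l3} for $\be,\bff$. So $\CF$ is a functor, and it is clearly exact.

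We now construct the inverse on a block. By (F2) and (F4), $\rho$ is a bijection from $\psi\CQ$ to $\rho(\psi)\bar\CQ$. We have $\rho(\exp\nu)=\exp(\operatorname{tr}\nu)$, where $\operatorname{tr}$ sums over fibers. An element of $\CN_X$ is determined by its principal parts, which can be arbitrary. Hence $\operatorname{tr}:\CN_X\to\bar\CN_{\bar X}$ is bijective, by (F2). It follows that $\rho$ is a bijection, natural in $B$, between the elements of $\CG_X(B)$ with reduction in $\psi\CQ$ and the elements of $\bar\CG_{\bar X}(B)$ with reduction in $\rho(\psi)\bar\CQ$.

Given an object of $\bar\CO_{[\rho(\psi)]}$, define $\ph=\rho^{-1}(\bph)$. By \eqref{eqn:rule} on the barred side and (F1), the triple $\ph,\be,\bff$ satisfies \eqref{eqn:l1}. Define $a,b$ from $\ph$ and solve \eqref{eqn:functor} for $e,f$. The computations above, with $a,b,\gamma,u$ inverted, show that $\ph,e,f$ satisfy \eqref{eqn:l1}--\eqref{eqn:l3}. This functor is inverse to $\CF$.

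Every $\bar\psi\in\bar\CG_{\bar X}$ lies in $\rho(\CG_X)$: lift its divisor to $X$ and adjust the constants. Finally, for $V$ in a block, $V$ and $\CF(V)$ have the same submodules. This gives the last statement.
\end{proof}

\noindent Together with Subsection~\ref{sub:km}, this proves Theorem~\ref{thm:abelian intro}.

\begin{remark}\label{rem:zeros}
As written, \cite[Definition 4.6]{NW} restricts only the poles of $\psi$. Some condition on the zeros is also needed. In type $A_3$ with $P=q^{\BZ}$, the loop weight $\psi=((1-z^{-1})^{-1},1,1+z^{-1})$ has its only pole in $\BC^*$ at $1\in P$. But $\rho(\psi)=1$, while $\dim L(\psi)>1$.
\end{remark}

\section{Tensor products}\label{sec:tensor}

We show that $\CF$ is compatible with tensor products.

\begin{itemize}[leftmargin=*]
\item Subsections~\ref{sub:natural}--\ref{sub:rigid} prove that triangular tensor products are unique.
\item Subsections~\ref{sub:J}--\ref{sub:monoidal} deduce Theorem~\ref{thm:monoidal intro}.
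\item Subsection~\ref{sub:finite} deduces Theorem~\ref{thm:finite}.
\end{itemize}

\subsection{Natural operators}\label{sub:natural}

Let $\CC$ be an essentially small category with a functor to $\CO$, which we omit from the notation. A \emph{natural operator} in $n$ variables is a family of linear endomorphisms of $V_1\otimes\dots\otimes V_n$, natural in $V_1,\dots,V_n\in\CC$. Its homogeneous components are again natural operators. The next result is proved in Appendix~\ref{app:density}.

\begin{proposition}\label{prop:density}
Let $\CC$ be $\CO_X$ or $\CO^\circ_X$. A natural operator in one variable which vanishes on all minimal modules of $\CC$ is zero.
\end{proposition}

\noindent Call $\CC$ \emph{separated} if a natural operator in one variable vanishes in each of two cases: it has negative degree and commutes with all $e(p)$, or it has positive degree and commutes with all $f(p)$. The same then holds for any one variable of an operator in several variables, as one sees by taking matrix coefficients in the others.

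\begin{corollary}\label{cor:separated}
The categories $\CO_X$ and $\CO_X^\circ$, equipped with the functor $\CF$ to $\bar\CO$, are separated.
\end{corollary}

\begin{proof}
If $L$ is minimal, so is $\CF(L)$. An operator of negative degree which commutes with all $\be(p)$ kills $\CF(L)$, by descending induction on the degree. An operator of positive degree kills the top piece, so it kills $\CF(L)$ if it commutes with all $\bff(p)$. Now apply Proposition~\ref{prop:density}.
\end{proof}

\subsection{Triangular products}

\begin{definition}\label{def:triangular}
A \emph{triangular product} on $\CC$ makes the graded vector space $V\otimes W$ into an object of $\CO$ for all $V,W\in\CC$, in such a way that the shifts add and the generators act by natural operators of the form
\[
e(p)\otimes1+\sum_{n\geq1}e(p)[n],\qquad1\otimes f(p)+\sum_{n\geq1}f(p)[n],\qquad\ph_i^\pm(z)\otimes\ph_i^\pm(z)+\sum_{n\geq1}\ph_i^\pm(z)[n].
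\]
The terms of \emph{order} $n$ have bidegrees $(1-n,n)$, $(-n,n-1)$ and $(-n,n)$, respectively.

For the subcategories $\CC=\CO_X,\CO_X^\circ$ of $\CO$, we also require $V\otimes W\in\CC$. The product is then called \emph{strict} if the usual associativity and unit maps of vector spaces are module maps, the unit being $L(1)$ in degree $0$.
\end{definition}

\noindent The loop weights of $V\otimes W$ are products of those of $V$ and $W$. So a triangular product on $\CO^\circ$ restricts to $\CO_X^\circ$. The following fact is familiar, at least in untwisted types. Appendix~\ref{app:dj} derives it from standard coproduct formulas.

\begin{proposition}\label{prop:dj}
For $\fg$ of finite type, the Drinfeld--Jimbo coproducts of $U_q(L\fg)$ and $U_q(L\fg^\sigma)$ define strict triangular products on $\CO^\circ$ and $\bar\CO^\circ$.
\end{proposition}

\subsection{Rigidity}\label{sub:rigid}

\begin{theorem}\label{thm:rigid}
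Any two triangular products on a separated category are intertwined by a unique natural operator $T=1+\sum_{n\geq1}T_n$, where $T_n$ has bidegree $(-n,n)$.
\end{theorem}

\begin{proof}
The lowest term of the difference of two such intertwiners commutes with all $e(p)\otimes1$, so it vanishes. This proves uniqueness.

Denote the two actions by $e,f,\ph^\pm$ and $e',f',\ph'^\pm$, and suppose that they agree in all orders below some $n\geq1$. Put $E(p)=e'(p)[n]-e(p)[n]$ and $F(p)=f'(p)[n]-f(p)[n]$. Take the part of bidegree $(1-n,n-1)$ of relation \eqref{eqn:r2} for both actions, and subtract. The right-hand sides involve only $\ph^\pm[n-1]$, so they cancel. We obtain
\begin{equation}\label{eqn:cocycle}
[E(p),1\otimes f(p')]=[F(p'),e(p)\otimes1]\qquad\text{for all }p,p'.
\end{equation}

\begin{claim}\label{claim:kunneth}
There is a natural operator $S$ of bidegree $(-n,n)$ such that $E(p)=[S,e(p)\otimes1]$ and $F(p)=[S,1\otimes f(p)]$ for all $p$.
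\end{claim}

\noindent Grant this for the moment, and conjugate the first action by $1+S$. The lower orders do not change, and now $E=F=0$. Let $H(z)=\ph_i'^\pm(z)[n]-\ph_i^\pm(z)[n]$. The order $n$ part of \eqref{eqn:r1} gives
\[
H(z)(e_j(w)\otimes1)=g_{ij}(z,w)(e_j(w)\otimes1)H(z).
\]
So the coefficients of $(\ph_i^\pm(z)\otimes\ph_i^\pm(z))^{-1}H(z)$ commute with all $e(p)\otimes1$. They have degree $-n$ in the first variable, hence $H=0$. Thus the two actions now agree in order $n$ as well. The product of the successive conjugations stabilizes on every graded piece of $V\otimes W$, and is the required $T$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:kunneth}]
Let $\sM_k$ be the quotient of $\bigoplus_{V,d}V_{d+k}^*\otimes V_d$ by the relations $\xi\theta\otimes v=\xi\otimes\theta v$, for all morphisms $\theta$ of $\CC$. Natural operators of degree $k$ are the linear functionals on $\sM_k$, and those of bidegree $(k,l)$ are the linear functionals on $\sM_k\otimes\sM_l$. Put $\sK=\BC[\Sigma]\otimes\sM_{1-n}$ and $\sK'=\BC[\Sigma]\otimes\sM_{n-1}$. Define
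\[
\partial:\sK\to\sM_{-n},\qquad p\otimes\xi\otimes v\mapsto\xi\otimes e(p)v-\xi e(p)\otimes v,
\]
and define $\partial':\sK'\to\sM_n$ in the same way using $f$. The transposes of these maps take commutators with $e$ and $f$. They are injective because $\CC$ is separated, so $\partial$ and $\partial'$ are surjective. By the K\"unneth formula, the sequence
\[
\sK\otimes\sK'\xrightarrow{(1\otimes\partial',\,-\partial\otimes1)}(\sK\otimes\sM_n)\oplus(\sM_{-n}\otimes\sK')\xrightarrow{\partial\otimes1+1\otimes\partial'}\sM_{-n}\otimes\sM_n\to0
\]
is exact. The pair $(E,F)$ is a functional on the middle term, and by \eqref{eqn:cocycle} it kills the image of the first map. It therefore descends to the required functional $S$.
\end{proof}

\subsection{A bicharacter}\label{sub:J}

From now on, we work in the setting of Subsection~\ref{sub:km}, and assume that
\begin{equation}\label{eqn:laced}
d_{ii}=2,\qquad d_{ij}\in\{0,-1\}\quad\text{for }i\neq j.
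\end{equation}

\begin{lemma}\label{lem:J}
There are elements $J(\phi,\phi')\in(B\otimes B')^\times$, multiplicative in each of $\phi\in\CG_X(B)$ and $\phi'\in\CG_X(B')$ and natural in $B$ and $B'$, such that
\[
J(A_z,\phi')=a_z(\phi'),\qquad J(\phi,A_w)=b_w(\phi)^{-1}.
\]
\end{lemma}

\begin{proof}
The divisor of $A_{(j,s)}$ is
\[
[j,sq^{-2}]-[j,sq^2]+\sum_{i\,:\,d_{ij}=-1}\big([i,sq]-[i,sq^{-1}]\big).
\]
Its two extreme terms lie on the $j$-th component and have coefficients $\pm1$. By division with remainder, these divisors extend to a basis of the group of divisors on $X$: add the points $[i,sq^k]$ with $i\in I$, $0\leq k\leq3$, and $s$ in a set of representatives of $P/q^{\BZ}$. Hence there are homomorphisms $\lambda_x:\CG_X\to\BZ$ with $\lambda_x(A_y)=\delta_{xy}$, almost all of which vanish on any given element.

Write $\log(A_w/A_y)=\sum_{k\geq1}\alpha_{y,k}(w-y)^k$, with $\alpha_{y,k}\in\CN_X$. These functions are linearly independent. Indeed, in a linear relation, choose a term $\alpha_{(j,s),k}$ such that no term with spectral parameter in $sq^{\BZ_{>0}}$ occurs, and then take $k$ maximal. It has a pole of order $k$ at $(j,sq^2)$, which no other term can cancel. Extend the $\alpha_{y,k}$ to a basis of $\CN_X$, and let $\lambda_{y,k}$ be the corresponding coordinates.

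Consider a family $c=(c_x(z))_{x\in X}$ of invertible power series over a commutative algebra, with $\log(c_x(z)/c_x(x))=\sum_{k\geq1}c_{x,k}(z-x)^k$. Put
\[
\langle\psi\exp(\nu),c\rangle=\prod_xc_x(x)^{\lambda_x(\psi)}\exp\Big(\sum_{x,k}\lambda_{x,k}(\nu)\otimes c_{x,k}\Big).
\]
This is multiplicative in both arguments, and $\langle A_w,c\rangle=c(w)$. Let $c(\phi')$ be the family $z\mapsto\langle\phi',\gamma(z,\cdot)\rangle$, and define
\[
J(\phi,\phi')=\langle\phi,a(\phi')\rangle\,\langle\phi',b(\phi)\rangle^{-1}\,\langle\phi,c(\phi')\rangle^{-1}.
\]
For $\phi=A_z$, the last two factors cancel by \eqref{eqn:gamma}. For $\phi'=A_w$, the first and last factors cancel.
\end{proof}

\noindent Evaluating $J$ on the Cartan currents of $V$ and $W$ gives a natural operator $J_{V,W}$ of bidegree $(0,0)$.

\subsection{The monoidal structure}\label{sub:monoidal}

We abbreviate $\CF(V)$ to $\bar V$.

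\begin{theorem}\label{thm:monoidal}
Assume \eqref{eqn:laced}. Suppose that we are given triangular products on $\CO_X$ and $\bar\CO_{\bar X}$, or on $\CO^\circ_X$ and $\bar\CO^\circ_{\bar X}$. Then there is a unique natural isomorphism of modules
\[
\CJ_{V,W}=J_{V,W}T_{V,W}:\CF(V)\otimes\CF(W)\xrightarrow{\sim}\CF(V\otimes W)
\]
with $T=1+\sum_{n\geq1}T_n$ and $T_n$ of bidegree $(-n,n)$. If both products are strict, then $(\CF,\CJ)$ is a monoidal functor.
\end{theorem}

\begin{proof}
On $V\otimes W$, the operators $e$ and $\ph$ preserve the filtration $V\otimes W_{\geq k}$, while $f$ and $\ph$ preserve the filtration $V_{\leq k}\otimes W$. On the associated graded spaces they act by $e\otimes1$, $1\otimes f$ and $\ph\otimes\ph$. By Subsection~\ref{sub:rules} and multiplicativity, $a,b,\bph$ preserve both filtrations, and induce $a\otimes a$, $b\otimes b$, $\bph\otimes\bph$. So the generators act on $\CF(V\otimes W)$ by
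\[
\be(z)\otimes a(z),\qquad b(w)\otimes\bff(w),\qquad\bph\otimes\bph
\]
plus terms of positive order. By \eqref{eqn:rule} and Lemma~\ref{lem:J},
\[
J\,(\be(z)\otimes1)=(\be(z)\otimes a(z))\,J,\qquad J\,(1\otimes\bff(w))=(b(w)\otimes\bff(w))\,J,
\]
and $J$ commutes with $\bph\otimes\bph$. Hence, after conjugation by $J^{-1}$, the action on $\CF(V\otimes W)$ is a triangular product of $\bar V$ and $\bar W$, natural in $V$ and $W$. Corollary~\ref{cor:separated} and Theorem~\ref{thm:rigid} now give the existence and uniqueness of $T$.

Assume that both products are strict. We have $\CF(L(1))=L(1)$. If $V$ or $W$ is $L(1)$, then $J=1$, and $T=1$ for degree reasons. It remains to show that the isomorphisms
\[
\Theta=\CJ_{U\otimes V,W}(\CJ_{U,V}\otimes1),\qquad\Theta'=\CJ_{U,V\otimes W}(1\otimes\CJ_{V,W})
\]
from $\bar U\otimes\bar V\otimes\bar W$ to $\CF(U\otimes V\otimes W)$ coincide. Call an operator on $U\otimes V\otimes W$ \emph{lower} if none of its components raises the degree in $U$. Clearly $\Theta'$ is lower.

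\begin{claim}\label{claim:lower}
The operator $\Theta$ is lower.
\end{claim}

\noindent Grant this, and consider the module endomorphism $\Theta'^{-1}\Theta-1=\sum_{k\geq0}S_k$ of $\bar U\otimes\bar V\otimes\bar W$, where $S_k$ has degree $-k$ in $U$. The operator $\Theta$ never lowers the degree in $W$. Neither does the part of $\Theta'$ of degree $0$ in $U$, which is $J_{U,V\otimes W}(1\otimes\CJ_{V,W})$. By multiplicativity of $J$, the parts of $\Theta$ and $\Theta'$ which preserve all three degrees both equal $J_{U,V}J_{U,W}J_{V,W}$. Hence $S_0$ strictly raises the degree in $W$.

Now $S_0$ commutes with the action of $\bff$ on the last two factors $\bar V\otimes\bar W$. Its component of lowest degree in $W$ therefore commutes with $1\otimes1\otimes\bff$. By separatedness, $S_0=0$. The first non-zero $S_k$ would then have $k>0$ and commute with $\be\otimes1\otimes1$, which is again impossible. Thus $\Theta=\Theta'$.
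\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:lower}]
The operators $\CJ_{U,V}\otimes1$ and $J_{U\otimes V,W}$ are lower, and so are their inverses. So it suffices to treat $T=T_{U\otimes V,W}$. By strictness, we may bracket both triple products as $U\otimes(V\otimes W)$. This shows that $\bff$ acts by lower operators on $\bar U\otimes\bar V\otimes\bar W$ and on $\CF(U\otimes V\otimes W)$. The two actions intertwined by $T$ are obtained from these by conjugating with $\CJ_{U,V}\otimes1$ and $J_{U\otimes V,W}^{-1}$. Hence $\bff$ is lower in both of them.

Suppose that $T_1,\dots,T_{n-1}$ are lower. The order $n$ part of the intertwining relation shows that $[T_n,1\otimes1\otimes\bff(p)]$ is lower. So any component of $T_n$ which raises the degree in $U$ commutes with all $1\otimes1\otimes\bff(p)$. It has degree $n>0$ in $W$, and hence vanishes.
\end{proof}

\noindent Theorem~\ref{thm:monoidal intro} follows from Theorem~\ref{thm:monoidal} and Proposition~\ref{prop:dj}.

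\subsection{Finite-dimensional modules}\label{sub:finite}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $\CY\subset\CG_X$ be the group generated by the $Y_{i,s}$ with $s\in P$. It contains $\CQ$, because $A_{(j,s)}=Y_{j,s}Y_{j,sq^2}\prod_{d_{ij}=-1}Y_{i,sq}^{-1}$. The divisors of the $Y_{i,s}$ are linearly independent, so $\rho$ is injective on $\CY$. By Theorem~\ref{thm:abelian}, $\CF$ is an isomorphism between the category of modules with loop weights in $\CY$ and the category of modules with loop weights in $\rho(\CY)$.

By Proposition~\ref{prop:highest}, the loop weights of objects of $\CC_P$ and $\CC_P^\sigma$ lie in $\CY$ and $\rho(\CY)$. Let $\operatorname{ht}:\CY\to\frac12\BZ$ be the homomorphism sending $Y_{i,s}$ to the height of the $i$-th fundamental weight, so that $\operatorname{ht}(A_y)=1$. These heights are $\sigma$-invariant, so $\operatorname{ht}(\psi)$ depends only on $\rho(\psi)(\infty)$. Therefore, placing the loop weight spaces of $\psi$ and $\rho(\psi)$ in degree $\operatorname{ht}(\psi)$ realizes $\CC_P$ and $\CC_P^\sigma$ as full subcategories of $\CO_X^\circ$ and $\bar\CO^\circ_{\bar X}$, compatibly with tensor products and with $\CF$. Since $\CF$ is exact and $\CF(L(\psi))\cong L(\rho(\psi))$, it restricts to a fully faithful functor $\CC_P\to\CC_P^\sigma$. This functor is monoidal by Theorem~\ref{thm:monoidal intro}.

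Let $V$ be the preimage of an object of $\CC_P^\sigma$. It is a finite-dimensional $\UU^0$-module with the required composition factors. We only need to check that the central element $c=\ph^+_{i,0}\ph^-_{i,0}$ acts on it by $1$. It acts unipotently, so it has a unipotent square root. Put $K=\ph^+_{i,0}c^{-1/2}$. Then
\[
[e_{i,0},c^{-1/2}f_{i,0}]=K-K^{-1},
\]
so these operators define an action of $U_q(\mathfrak{sl}_2)$, after rescaling. As $q$ is not a root of unity, $K$ is semisimple \cite[Proposition 2.3]{J}. Then $c^{1/2}=\ph^+_{i,0}K^{-1}$ is both semisimple and unipotent, so $c=1$.
\end{proof}

\appendix

\section{Minimal modules detect natural operators}\label{app:density}

Fix $\br$, and let $\CC$ be $\CO_X$ or $\CO_X^\circ$. Let $\UU_{j',j}\subset\UU^{\br}$ consist of the finite sums
\begin{equation}\label{eqn:R}
R=\sum_\mu f^{(j')}(p'_\mu)\,\kappa_\mu\,e^{(j)}(p_\mu),
\end{equation}
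where the $\kappa_\mu$ lie in the subalgebra generated by the $\ph^\pm_{i,k}$ and $(\ph^\pm_{i,0})^{-1}$. These subspaces span $\UU^{\br}$.

\begin{claim}\label{claim:detect}
Let $V\in\CC$ have shift $\br$, and fix $d,j,j'$. There is a finite direct sum $L\in\CC$ of minimal modules, of shift $\br$ and top degree $d+j$, such that every $R\in\UU_{j',j}$ which kills $L_d$ also kills $V_d$.
\end{claim}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
Let $S$ be a natural operator of degree $k$ which vanishes on minimal modules. Fix $V$ of shift $\br$, a degree $d$, and $n\geq0$ such that $V$ vanishes in degrees above $d+n$. Choose $L^n,L^{n-1},\dots,L^0$ in this order, where $L^j$ is given by Claim~\ref{claim:detect} for the module $V\oplus\bigoplus_{l>j}L^l$ and $j'=j-k$. If $j'<0$, take $L^j=0$ and $\UU_{j',j}=0$. Put $M=V\oplus\bigoplus_jL^j$.

Let $v_1,\dots,v_N$ be a basis of $M_d$. By naturality, $S$ preserves the submodule of $M^{\oplus N}$ generated by $(v_1,\dots,v_N)$. So $S$ acts on $M_d$ as an element of $\UU^{\br}$ of degree $k$, which we may take to be $R_0+\dots+R_n$ with $R_j\in\UU_{j-k,j}$.

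We show by induction that $R_j$ kills $V_d$ and all $L^l_d$ with $l>j$. On $L^j_d$, the $R_l$ with $l>j$ vanish for degree reasons, those with $l<j$ vanish by induction, and $S$ vanishes by hypothesis. Hence $R_j$ kills $L^j_d$, and the choice of $L^j$ completes the induction. Thus $S$ kills $V_d$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:detect}]
Put $n=j'+j$. For $R$ as in \eqref{eqn:R} and a loop weight $\phi$ over $B$, define
\[
H(\phi)=\sum_\mu\kappa_\mu(\phi)\cdot D\Upsilon(p'_\mu)\otimes D\Upsilon(p_\mu)\in B\otimes\BC[\Sigma^n].
\]

\emph{Step 1: reduction to a finite jet of $H$.} By \eqref{eqn:r3}, the map $p\mapsto e^{(j)}(p)|_{V_d}$ factors through the $\Lambda_j$-module $\mathsf S=D\Upsilon(\BC[\Sigma^j])$. It kills $\fb\mathsf S$, for some ideal $\fb\subset\Lambda_j$ of finite codimension supported on orbits in $X^j$. By the Artin--Rees lemma, it kills $\mathsf S\cap\fb^l\BC[\Sigma^j]$ for large $l$, so it extends to a linear map on $\BC[\Sigma^j]/\fb^l\BC[\Sigma^j]$. The same applies to $f^{(j')}$ on $V_{d+j}$.

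Consequently, there are a finite set $X_0\subset X$ and an integer $\ell\geq2$ with the following property. Let $Z_0\subset\Sigma$ be the subscheme consisting of the points of $X_0$ with multiplicity $\ell$. Then $R$ kills $V_d$ as soon as $H(\phi)$ vanishes on $Z_0^n$ for each of the finitely many $\phi\in\CG_X(B)$ by which $\ph$ acts on the summands $V_{d+j,\psi}$. It suffices to find, for one such $\phi$, a minimal module which forces this vanishing.

\emph{Step 2: a deformation of $\phi$.} Choose complex numbers $c_{k,l}$, for $1\leq k\leq n$ and $1\leq l\leq\ell$, which are linearly independent over $\mathbb Q$. Let $t$ be a formal variable, and let $Z_k$ be the set of points $x\exp(c_{k,l}t)$ with $x\in X_0$ and $1\leq l\leq\ell$. On a component of $\Sigma$ which meets $\bigcup_kZ_k$, put
\[
\phi_t(z)=\phi(z)\Big(1+\frac{tz}{\prod_s(z-s)}\Big),
\]
where $s$ runs over the points of $\bigcup_kZ_k$ in that component. Put $\phi_t=\phi$ on the other components. The new factor equals $1$ at $0$ and $\infty$, and $\phi_t\bmod t^N$ lies in $\CG_X(B[t]/t^N)$. Hence $L=L(\phi_t\bmod t^N)$, with top degree $d+j$, is a minimal module in $\CC$ of shift $\br$.

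\emph{Step 3: residues.} Over $B((t))$, the function $\phi_t$ has a simple pole with invertible residue at every point of every $Z_k$. Fix $\mathbf x\in Z_1\times\dots\times Z_n$. By the choice of the $c_{k,l}$, the functions $g(y_k,y_l)$ for $k\neq l$, and their denominators, are regular and non-zero at $\mathbf x$. The poles which contribute to \eqref{eqn:residue} for $\phi_t$ lie in a finite set and have bounded orders, independently of $p$. Choose $p_k\in\BC((t))[\Sigma]$ congruent to $1$ at $x_k$ and to $0$ at the other points of this set, to high order. Then rescale $p_k$ by a power of $t$, so that its coefficients lie in $\BC[[t]]$. Applying \eqref{eqn:residue} twice gives
\[
e(p_1)\cdots e(p_{j'})\,R\,f(p_n)\cdots f(p_{j'+1})\,v=C_{\mathbf x}\,H(\phi_t)(\mathbf x)\,v,
\]
with $C_{\mathbf x}\in B((t))^\times$ independent of $R$ and $N$. If $R$ kills $L_d$, the left-hand side is divisible by $t^N$. Hence all the values $H(\phi_t)(\mathbf x)$ are divisible by $t^{N-N_0}$, with $N_0$ independent of $R$ and $N$.

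Finally, reduce $H(\phi_t)$ modulo the polynomials $\prod_{s\in Z_k}(y_k-s)$, taken component by component. By Lagrange interpolation, the remainder is a combination of the values $H(\phi_t)(\mathbf x)$ with fixed coefficients over $\BC((t))$. For $N$ large, independently of $R$, the remainder is thus divisible by $t$. Setting $t=0$ shows that $H(\phi)$ vanishes on $Z_0^n$.
\end{proof}

\section{The Drinfeld--Jimbo coproduct}\label{app:dj}

We treat twisted and untwisted types together, and drop the bars. Our convention for the Chevalley generators is
\[
\Delta(E_j)=E_j\otimes1+K_j\otimes E_j,\quad\Delta(F_j)=F_j\otimes K_j^{-1}+1\otimes F_j,\quad\Delta(K_j)=K_j\otimes K_j.
\]
Let $\bT_j$ be Lusztig's automorphisms $T''_{j,1}$. We use three known facts.

\begin{enumerate}[label=(\roman*),leftmargin=*]
\item We have $\ph^\pm_{i,0}=K_i^{\pm1}$. Up to non-zero scalars, $e_{i,r}=\bT_{(i)}^{-r}(E_i)$ and $f_{i,-r}=\bT_{(i)}^{-r}(F_i)$, where $\bT_{(i)}$ is the automorphism attached to the $i$-th fundamental translation in the extended affine Weyl group \cite{B,D1,D2}.

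\item We have $\Delta(\bT_j^{-1}R)=L_j^{-1}\cdot(\bT_j^{-1}\otimes\bT_j^{-1})\Delta(R)\cdot L_j$ for all $R$, where $L_j$ is a power series in $F_j\otimes E_j$ with constant term $1$ \cite[Section 37.3]{Lu}.

\item If $v$ and $v'$ are killed by all $e_{i,d}$, then $\ph_i^\pm(z)$ acts on $v\otimes v'$ as $\ph_i^\pm(z)\otimes\ph_i^\pm(z)$. See \cite[Section 12.2]{CP1} for untwisted types, and \cite{D1}, \cite[Section 2.4]{H1} for twisted types.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:dj}]
The coproduct is coassociative and graded, and the $K_i$ are group-like. So it defines a strict product on $\CO^\circ$, and we must show that it is triangular.

Let $r\geq0$ and $\bT=\bT_{(i)}^{-r}$. Up to a diagram automorphism, which commutes with $\Delta$, we have $\bT=\bT_{j_1}^{-1}\cdots\bT_{j_N}^{-1}$ for a reduced word. Iterating (ii) gives
\[
\Delta(\bT R)=L^{-1}\cdot(\bT\otimes\bT)\Delta(R)\cdot L,
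\]
where $L$ is a product of series with constant term $1$ in elements of weights $(-\beta_k,\beta_k)$, and $\beta_k=s_{j_1}\cdots s_{j_{k-1}}(\alpha_{j_k})$. The $\beta_k$ are the positive affine roots made negative by the translation underlying $\bT_{(i)}^r$. This translation subtracts a multiple of $\delta$ from $\alpha_i$ and fixes the other finite simple roots. So the finite part of each $\beta_k$ has positive height. Thus $L$ acts on $V\otimes W$ as $1$ plus terms of bidegrees $(-n,n)$ with $n>0$.

Taking $R=E_i$ and $R=F_i$, we see that $e(p)$ has the shape required in Definition~\ref{def:triangular} when $p$ is a polynomial in $z$, and $f(p)$ does when $p$ is a polynomial in $z^{-1}$. Both spaces of polynomials surject onto every finite-dimensional quotient ring of $\BC[\Sigma]$. By Lemma~\ref{lem:rational}, applied to $V$, $W$ and $V\otimes W$, the conclusion holds for all $p$.

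Since $e(p)\otimes1$ commutes with $1\otimes f(p')$, relation \eqref{eqn:r2} shows that $\ph_i^\pm(z)$ has only terms of order $n\geq0$. Put
\[
Z=(\ph_i^\pm(z)\otimes\ph_i^\pm(z))^{-1}\ph_i^\pm(z)[0]-1.
\]
By \eqref{eqn:r1}, $Z$ commutes with all $e(p)\otimes1$ and $1\otimes f(p)$. Let $V$ and $W$ be minimal. By (iii), $Z$ kills $V_{\mathrm{top}}\otimes W_{\mathrm{top}}$, and hence it kills $V_{\mathrm{top}}\otimes W$. By descending induction on the degree in $V$, it kills $V\otimes W$. Applying Proposition~\ref{prop:density} in each variable, with $X=\Sigma$, gives $Z=0$.
\end{proof}

\end{document}
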